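\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eqdef}{\overset{\mbox{\tiny{def}}}{=}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\To}{\mathcal{S}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Dat}{\mathscr{D}}
\newcommand{\hk}{\hat{k}}
\newcommand{\va}{\vec{\alpha}}
\newcommand{\vb}{\vec{\beta}}
\newcommand{\trho}{\widetilde{\rho}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
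\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[The Euler-Einstein system beyond radiation]{The Global Future of Perturbed FLRW Solutions to the Euler-Einstein System with a Positive Cosmological Constant Beyond the Radiation Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Euler-Einstein system with a positive cosmological constant and equation of state $p=c_s^2\rho$. Its FLRW solutions on $[0,\infty)\times\T^3$ are known to be future stable when $0\le c_s^2\le 1/3$. We prove that when $1/3<c_s^2<2/3$, every sufficiently small perturbation has a future causally geodesically complete development whose metric stays close to the FLRW metric. No assumption is made on symmetry, vorticity, or the set where the fluid is at rest. We determine the late-time behavior of the fluid uniformly in space, and we prove that the fractional density gradient blows up at infinity for an open set of data accumulating at the FLRW data, as Rendall predicted. We also show that our decay estimates fail when $c_s^2\ge 2/3$.
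\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A spacetime $(\mathcal M,g)$ filled with a self-gravitating perfect fluid is governed by the Euler-Einstein system. For the equation of state $p=K\rho$, where the constant $K=c_s^2$ is the square of the \emph{speed of sound}, the system is
\begin{equation}\label{E:EE}
\Ric-\tfrac12Rg+\Lambda g=T,\qquad \dv T=0,\qquad T=(1+K)\rho\,u^\flat\otimes u^\flat+K\rho\,g .
\end{equation}
Here $\rho>0$ is the \emph{proper energy density}, the \emph{four-velocity} $u$ is a future-directed unit timelike vectorfield, and $\Lambda>0$ is the \emph{cosmological constant}. On $[0,\infty)\times\T^3$ there are the Friedmann-Lema\^{\i}tre-Robertson-Walker (FLRW) solutions, in which a uniform fluid is at rest in a metric $-dt^2+a^2(t)\sum_i(dx^i)^2$ with exponentially growing scale factor $a$.

Rodnianski and Speck \cite{RS} proved that these solutions are future stable under irrotational perturbations when $0<K<1/3$, and they left open what happens when $K>1/3$. In that regime the expansion amplifies the fluid velocity instead of damping it, so that a perturbation of size $\eps$ becomes ultra-relativistic after a time of order $|\ln\eps|$. We follow the solution through this transition and out to infinity. The following summary is made precise in Sections \ref{S:Global} and \ref{S:Asymptotics}.

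\begin{quote}
\textbf{Main Results.} Let $1/3<K<2/3$, and consider smooth data for \eqref{E:EE} on $\T^3$ that are sufficiently close to FLRW data in a Sobolev norm.
\begin{enumerate}
\item The maximal globally hyperbolic development is future causally geodesically complete. To the future of the data, $g=-dt^2+\bar g$ on $[0,\infty)\times\T^3$, and $a^{-2}\bar g$ stays close to the flat metric and converges in $C^1$ (Theorems \ref{T:Global}, \ref{T:Complete}, and \ref{T:Asymptotics}).
\item The spatial part of the one-form $\rho^{K/(1+K)}u^\flat$ converges in $C^1$, up to a constant factor, to a one-form $\xi_\infty$. Where $\xi_\infty=0$, the fluid comes to rest and $\rho\sim a^{-3(1+K)}$. Elsewhere its speed tends to that of light and $\rho\sim a^{-2(1+K)/(1-K)}$. One formula describes both regimes and the layer between them (Theorem \ref{T:Asymptotics}).
\item If $\xi_\infty\not\equiv0$, then the fractional density gradient $\partial_i\rho/\rho$ is unbounded as $t\to\infty$ if and only if $\xi_\infty$ has a zero. For an open set of data whose closure contains the FLRW data, its supremum is comparable to $a^{3K-1}$ at late times (Theorem \ref{T:Rendall}).
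\end{enumerate}
\end{quote}

\begin{remark}
Together with the results recalled below, (1) gives future completeness of all small perturbations of the FLRW solutions in the range $0\le K<2/3$. For $K>1/3$ it is the metric that is stable. By (2), the fluid in general does not stay close to the FLRW fluid.
\end{remark}

\begin{remark}
The gradient in (3) is taken in comoving coordinates, as in \cite{BMO,Ol24}. Its length with respect to $\bar g$ is $O(a^{3K-2})$. Proposition \ref{P:Breakdown} shows that the corresponding decay of the velocity gradient fails for $K\ge2/3$. We do not know whether completeness fails there as well.
\end{remark}

\begin{remark}
The number of derivatives in our smallness assumption is of order $(2-3K)^{-1}$. We have not tried to minimize it.
\end{remark}

\subsection{Comparison with previous work}

We first recall the range $K\le1/3$. The proof in \cite{RS} builds on Ringstr\"om's work \cite{Ri} on scalar fields. Speck \cite{Sp} removed the assumption of irrotationality. L\"ubbe and Valiente Kroon \cite{LVK} treated $K=1/3$, Had\v{z}i\'c and Speck \cite{HS} treated $K=0$, and Oliynyk \cite{Ol16} gave a single proof for $0<K\le1/3$.

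For $K>1/3$, the formal expansions of Lim, van Elst, Uggla, and Wainwright \cite{LEUW} and of Rendall \cite{Re} indicate that the fluid velocity becomes asymptotically null, or \emph{extremely tilted}. Rendall observed that the expansions break down where the leading coefficient of the velocity vanishes, and he predicted that the fractional density gradient blows up there. Rigorous work has since gone in two directions.

The first concerns perturbations of homogeneous \emph{tilted} fluids, whose velocity vanishes nowhere. On a fixed background their stability was proved by Oliynyk \cite{Ol21} and by Marshall and Oliynyk \cite{MO}. For the coupled system, Fournodavlos, Marshall, and Oliynyk proved it on $\mathbb S^3$ for $1/3<K<3/7$ \cite{FMO1}, and for two fluids on $\T^3$ for $1/3<K<5/7$ \cite{FMO2}. These theorems do not cover a neighborhood of the FLRW data, and the density spikes predicted by Rendall are absent from their solutions.

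The second concerns perturbations of the fluid at rest, and it is the closest to our work. Oliynyk \cite{Ol24} studied $\T^2$-symmetric solutions of the Euler equations on a \emph{fixed} de Sitter background. His theorems give global existence for $1/3<K<1/2$ and blow-up of the fractional density gradient for $1/3<K<4/9$. He named the removal of the symmetry and the coupling to gravity as the remaining steps toward Rendall's conjecture. For the coupled system the evidence has, to our knowledge, been numerical: see Beyer, Marshall, and Oliynyk \cite{BMO} for Gowdy symmetry, Marshall \cite{Ma} for $U(1)$ symmetry, and \cite[Section 1.1]{OO} for a recent survey. We carry out both steps, in the larger range $1/3<K<2/3$.

\subsection{Comments on the analysis}

Let $v$ be the three-velocity, $\gamma=(1-|v|^2)^{-1/2}$, and $\mu=3K-1$. If spatial derivatives are ignored, then $W=\gamma^{1-K}v$ is proportional to $a^\mu$. This variable was used in one space dimension in \cite{Ol24}. Near a simple zero of $W$, the fluid thus passes from rest to nearly the speed of light across a layer of coordinate width $a^{-\mu}$. Each spatial derivative should therefore cost a factor $a^\mu$, while it enters the equations with a factor $a^{-1}$. This suggests that derivative terms are integrable in time exactly when $\mu<1$, that is, $K<2/3$.

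We turn this count into a proof with two norms. A low order norm is propagated along the flow lines, with the sharp rate $a^\mu$ for first derivatives. A high order energy is allowed to grow, at a rate slightly above $a^\mu$ per derivative times a factor that is \emph{independent of the number of derivatives}. Interpolation then recovers the derivative lost in the low order estimate. This way of using many derivatives comes from the work of Fournodavlos, Rodnianski, and Speck on Big Bang formation \cite{RS22,FRS}.

The main difficulty is the high order estimate. The symmetrizer of the Euler equations degenerates as $\gamma\to\infty$, and $\gamma$ ranges from $1$ to about $a^{\mu/(1-K)}$ on a single slice. The splitting of $v$ into modulus and direction used in \cite{FMO2} is singular at $v=0$. Instead we regard $(\gamma^{-1},v)$ as a point of the closed upper hemisphere of $\mathbb S^3$, and we write the Euler equations as a system of five equations with a Lagrange multiplier. Projecting out the multiplier gives a symmetric system whose coefficients are smooth on the whole closed hemisphere (Proposition \ref{P:Symmetric}). The function $\gamma^{-1}$ plays a role like that of the sound speed in the Makino-Ukai-Kawashima treatment of vacuum \cite{MUK}. The degenerate weight is needed only at top order. Below it we use transport estimates, as is done in \cite{FMO1}.

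For the metric we use Gaussian coordinates and a parallel frame. The symmetric hyperbolic form of the Einstein equations in this gauge is due to Fournodavlos and Smulevici \cite{FS} in vacuum; see also \cite{ERW}.

\subsection{Outline of the structure of the paper}
\begin{itemize}
\item Sections \ref{S:Notation} and \ref{S:System} fix the notation, the initial value problem, and the background solutions.
\item Section \ref{S:Reduced} derives the reduced equations and a continuation principle.
\item Section \ref{S:Norms} defines the norms, and Section \ref{S:Sobolev} draws the consequences of the bootstrap assumption.
\item Section \ref{S:Global} proves global existence and completeness, and treats $K\ge2/3$.
\item Section \ref{S:Asymptotics} gives the asymptotics and the blow-up of the density gradient.
\end{itemize}

\section{Notation}\label{S:Notation}

After a constant rescaling of $g$, $u$, and $\rho$, we assume that $\Lambda=3$. We use standard coordinates $x^i$ on $\T^3=(\mathbb R/2\pi\mathbb Z)^3$. Lowercase Latin indices refer to these coordinates, and capital ones to an orthonormal spatial frame. Repeated indices are summed from $1$ to $3$. We write $\I$ for the identity matrix, $D$ for the connection of $g$, and $\bar D$ for that of a spatial metric $\bar g$.

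The symbol $\partial$ denotes the \emph{spatial} coordinate gradient, $\partial^j$ the array of spatial derivatives of order $j$, and $\partial_{\va}$ the spatial derivative with multi-index $\va$. For an array, $|\cdot|$ is the Euclidean norm. Function space norms are taken componentwise on $\T^3$ at a fixed time.

We assume throughout that $1/3<K<1$. From Section \ref{S:Norms} on we assume that $K<2/3$, except in Section \ref{SS:Breakdown}. We set
\begin{equation}\label{E:parameters}
\mu\eqdef3K-1,\qquad\delta\eqdef\frac{2-3K}{3},\qquad\nu\eqdef\mu+\delta,\qquad\sigma\eqdef\mu+2\delta .
\end{equation}
Thus $1-\mu=3\delta$, $1-\nu=2\delta$, $1-\sigma=\delta$, and $\mu+\sigma=2\nu$. Constants $C$ may depend on $K$, on the background solution, and on the number $N$ of derivatives. Unless we say otherwise, they do not depend on the perturbation or on the time interval.

\section{The Euler-Einstein System and the Background Solutions}\label{S:System}

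\subsection{The initial value problem}
With $\phi\eqdef(1+K)^{-1}\ln\rho$, the equation $\dv T=0$ is equivalent to
\begin{equation}\label{E:Euler}
u(\phi)+\dv u=0,\qquad D_uu+K\big(\operatorname{grad}\phi+u(\phi)u\big)=0 .
\end{equation}
An \emph{initial data set} $\Dat=(\mathring g,\mathring k,\mathring\rho,\mathring u)$ on $\T^3$ consists of a smooth Riemannian metric, second fundamental form, positive density, and tangential part of the four-velocity. They are required to satisfy the constraints
\begin{equation}\label{E:constraints}
\bar R+(\tr k)^2-|k|^2=6+2T(e_0,e_0),\qquad\dv k-d\tr k=T(e_0,\cdot),
\end{equation}
where $e_0$ is the future unit normal and $k(X,X')=g(D_Xe_0,X')$. We measure the distance between two data sets by
\[
d_N(\Dat,\Dat')\eqdef\|\mathring g-\mathring g'\|_{H^{N+1}}+\|\mathring k-\mathring k'\|_{H^N}+\|\mathring\rho-\mathring\rho'\|_{H^N}+\|\mathring u-\mathring u'\|_{H^N}.
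\]
We rely on the following classical result \cite{CB58,CBG}; see also \cite{CB09}.

\begin{theorem}[Choquet-Bruhat; Choquet-Bruhat and Geroch]\label{T:MGHD}
Every initial data set has a smooth maximal globally hyperbolic development with $\rho>0$. It is unique up to isometry, and every globally hyperbolic development of the data embeds in it by an isometry that preserves the fluid and the initial slice.
\end{theorem}

\subsection{The background solutions}
Fix $\mathring a,\bar\rho>0$. The corresponding FLRW solution is
\[
\widetilde g=-dt^2+a^2\sum_i(dx^i)^2,\quad\widetilde u=\partial_t,\quad\trho=\bar\rho\,a^{-3(1+K)},\quad\omega\eqdef\frac{\dot a}{a}=\sqrt{1+\trho/3},\quad a(0)=\mathring a .
\]
We denote its data by $\widetilde\Dat$. It satisfies $\dot\omega=-\frac12(1+K)\trho$. Since $\omega\ge1$ and $3(1+K)=4+\mu$, we have
\begin{equation}\label{E:background}
\trho\le Ce^{-(4+\mu)t},\qquad0\le\omega-1\le Ce^{-4t},\qquad C^{-1}e^t\le a\le Ce^t .
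\end{equation}
We use these bounds without further comment.

\section{The Reduced Euler-Einstein System}\label{S:Reduced}

\subsection{Gaussian coordinates and the unknowns}
A \emph{Gaussian solution on $[0,T)$} is a smooth solution of \eqref{E:EE} on $[0,T)\times\T^3$, with $\rho>0$ and $g=-dt^2+\bar g_{ij}dx^idx^j$, that induces the given data at $t=0$. By Theorem \ref{T:MGHD} and the normal exponential map, it exists for small $T$ and is unique. All the equations below are identities satisfied by such a solution, so no propagation of constraints is needed.

Let $e_0=\partial_t$. Let $e_I$ be the spatial orthonormal frame whose components at $t=0$ form the matrix $\mathring g^{-1/2}$ and which is parallel along $e_0$. Then
\begin{equation}\label{E:connection}
D_{e_0}e_0=D_{e_0}e_I=0,\qquad D_{e_I}e_0=k_{IJ}e_J,\qquad D_{e_I}e_J=k_{IJ}e_0+\Gamma_{IJL}e_L .
\end{equation}
The gravitational unknowns are the $3\times3$ matrices $E,\hk,b$ defined by
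\[
e_I=a^{-1}E_I^i\partial_i,\qquad\hk_{IJ}=k_{IJ}-\omega\delta_{IJ},\qquad\Gamma_{IJL}=\epsilon_{JLM}b_{IM}.
\]
By Koszul's formula, $a\,b$ is linear in $\partial E$, with coefficients that are smooth functions of the invertible matrix $E$.

For the fluid we define $v$, $\gamma$, $\B$, $y$, $q$, $z$, $W$, and $m$ by
\begin{gather*}
u=\gamma\B,\qquad\B=e_0+v_Ie_I=\partial_t+\B^i\partial_i,\qquad y=\gamma^{-1}=e^{-q}=\sqrt{1-|v|^2},\\
\rho=\trho\,e^{(1+K)(z-q)},\qquad W=\gamma^{1-K}v,\qquad m=\rho\gamma^2=\trho\,e^{(1+K)z+(1-K)q}.
\end{gather*}
The point $Y\eqdef(y,v)$ lies in the closed hemisphere $\mathbb S^3_+\eqdef\{|Y|=1,\ y\ge0\}$. For any derivative $d$, this gives
\begin{equation}\label{E:sphere}
v\cdot dv=y^2\,dq .
\end{equation}
Finally, we set
\[
V\eqdef(z,q,v)\in\mathbb R^5,\qquad\U\eqdef(V,E,\hk,b),\qquad\Upsilon\eqdef\operatorname{diag}\big(\sqrt K\,y,\sqrt{1-K}\,y,1,1,1\big).
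\]
On the background, $V$, $E-\I$, $\hk$, and $b$ vanish.

\begin{definition}\label{D:regular}
A \emph{regular coefficient} is a function $G(Y,E)$ that is smooth on a neighborhood of $\mathbb S^3_+\times\{|E-\I|\le1/2\}$. We regard it as a function of $(V,E)$ through $y=e^{-q}$.
\end{definition}

Since $\partial_qG=-y\,\partial_yG$ and $\partial_zG=0$, all derivatives of a regular coefficient with respect to $(V,E)$ are bounded on this set, even though $q$ is not. For the same reason, its differential satisfies
\begin{equation}\label{E:regular}
|dG[\dot V,\dot E]|\le C\big(|\Upsilon\dot V|+|\dot E|\big).
\end{equation}

\subsection{The gravitational equations}
We have $T_{00}=m(1+K|v|^2)$ and $T_{0I}=-(1+K)mv_I$. We set
\[
\mathcal T\eqdef(1+K)m\,v\otimes v+\tfrac12(1-K)(\rho-\trho)\I,\qquad(\curl S)_{AB}\eqdef\epsilon_{AIJ}\,e_IS_{JB}.
\]
Since $\rho=my^2$, each component of $\mathcal T$, $T_{00}-\trho$, and $T_{0I}$ has the form $mP(Y)-\trho P(1,0)$ with $P$ a polynomial. We call such expressions \emph{matter terms}. The letter $Q$ stands for any quadratic form in $(\hk,b)$ with constant coefficients.

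\begin{proposition}[The equations for the metric]\label{P:Gravity}
A Gaussian solution satisfies
\begin{subequations}
\begin{align}
\partial_tE&=-\hk E,\label{E:Eeq}\\
\partial_t\hk+\curl b&=-3\omega\hk+\omega(\tr\hk)\I+\mathcal T-(T_{00}-\trho)\I+Q,\label{E:keq}\\
\partial_tb_{IM}-(\curl\hk)_{IM}&=-\omega b_{IM}+\epsilon_{MIP}T_{0P}+Q,\label{E:beq}
\end{align}
\end{subequations}
and the principal part of \eqref{E:keq}--\eqref{E:beq} is symmetric. In addition,
\begin{subequations}
\begin{align}
\partial_t\hk+3\omega\hk+\omega(\tr\hk)\I&=-(\tr\hk)\hk-\overline{\Ric}+\mathcal T,\label{E:ADM}\\
\bar R&=2(T_{00}-\trho)-4\omega\tr\hk+|\hk|^2-(\tr\hk)^2,\label{E:Ham}\\
\overline{\Ric}-\tfrac12\bar R\,\I&=\curl b+Q .\label{E:spatialEinstein}
\end{align}
\end{subequations}
\end{proposition}

\begin{proof}
Equation \eqref{E:Eeq} follows from $[e_0,e_I]=-k_{IJ}e_J$. Let $R(X,X')=[D_X,D_{X'}]-D_{[X,X']}$. By \eqref{E:connection},
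\begin{equation}\label{E:curvature}
\begin{aligned}
g(R(e_0,e_I)e_0,e_J)&=(\partial_tk+k^2)_{IJ},\\
g(R(e_0,e_I)e_J,e_L)&=\partial_t\Gamma_{IJL}+k_{IP}\Gamma_{PJL}.
\end{aligned}
\end{equation}
The first identity, the Gauss equation, and \eqref{E:EE} give
\[
\partial_tk+(\tr k)k+\overline{\Ric}=3\I+(1+K)m\,v\otimes v+\tfrac12(1-K)\rho\,\I .
\]
Subtracting the same equation for the background gives \eqref{E:ADM}. The first constraint in \eqref{E:constraints} gives \eqref{E:Ham} in the same way.

In three dimensions, the $AB$ component of $\overline{\Ric}-\frac12\bar R\,\I$ equals $\frac14\epsilon_{AIJ}\epsilon_{BLM}\,\bar g(\bar R(e_I,e_J)e_L,e_M)$. Since $\bar g(\bar R(e_I,e_J)e_L,e_M)=e_I\Gamma_{JLM}-e_J\Gamma_{ILM}+Q$, we obtain \eqref{E:spatialEinstein}. Inserting \eqref{E:Ham} and \eqref{E:spatialEinstein} into \eqref{E:ADM} yields \eqref{E:keq}.

By the pair symmetry of the curvature and the Codazzi equation, the second line of \eqref{E:curvature} also equals $\bar D_Jk_{LI}-\bar D_Lk_{JI}$. Contracting with $\frac12\epsilon_{JLM}$ gives
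\[
\partial_tb_{IM}+k_{IP}b_{PM}=S_{MI},\qquad S_{MI}\eqdef\epsilon_{MJL}\bar D_J\hk_{LI}=(\curl\hk)_{MI}+Q .
\]
The second constraint in \eqref{E:constraints} says that $\epsilon_{PMI}S_{MI}=T_{0P}$. Hence $S_{MI}=S_{IM}+\epsilon_{MIP}T_{0P}$, which proves \eqref{E:beq}. For each column of $\hk$ and $b$, the principal part is that of Maxwell's equations, and so it is symmetric.
\end{proof}

\subsection{The fluid equations}
Let
\[
S_0\eqdef-\tr\hk-\Gamma_{IJI}v_J,\qquad S_J\eqdef-\hk_{JI}v_I-\Gamma_{ILJ}v_Iv_L .
\]

\begin{lemma}\label{L:Fluid}
With $\lambda\eqdef(1-K)\B q+K\B z-\mu\omega$, a Gaussian solution satisfies
\begin{subequations}
\begin{align}
\B z+e_Iv_I&=S_0,\label{E:zeq}\\
(1-K)\B q-Ke_Iv_I&=\mu\omega-KS_0+\lambda,\label{E:qeq}\\
\B v_J+Ky^2e_J(z-q)&=S_J-\lambda v_J .\label{E:veq}
\end{align}
\end{subequations}
Consequently, with $\R_J\eqdef S_J-Ky^2e_J(z-q)+Kv_J(e_Iv_I-S_0)$,
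\begin{equation}\label{E:Weq}
\B W=\mu\omega W+\gamma^{1-K}\R,\qquad\B q=\frac{\mu\omega|v|^2+v\cdot\R}{1-K|v|^2}.
\end{equation}
\end{lemma}

\begin{proof}
Up to an additive constant, $\phi=z-q-3\ln a$. After division by $\gamma$ and $\gamma^2$ respectively, the equations \eqref{E:Euler} become
\[
\B(\phi+q)+\dv\B=0,\qquad D_\B\B+Ky^2\operatorname{grad}\phi+(\B q+K\B\phi)\B=0 .
\]
By \eqref{E:connection}, $\dv\B=3\omega+e_Iv_I-S_0$ and $g(D_\B\B,e_J)=\B v_J+\omega v_J-S_J$. Since $\lambda=\omega+\B q+K\B\phi$, we obtain \eqref{E:zeq} and \eqref{E:veq}. Equation \eqref{E:qeq} is the definition of $\lambda$ combined with \eqref{E:zeq}.

In $\B W=\gamma^{1-K}(\B v+(1-K)v\,\B q)$ the terms containing $\lambda$ cancel, which gives the first equation in \eqref{E:Weq}. The second follows on taking the scalar product with $v$, because \eqref{E:sphere} implies that $v\cdot\B W=\gamma^{1-K}(1-K|v|^2)\B q$.
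\end{proof}

We will use \eqref{E:Weq} at low order. At high order we use the next proposition. Let $\Pi\eqdef\operatorname{diag}(1,1,0,0,0)$, so that
\begin{equation}\label{E:dUpsilon}
d\Upsilon=-(dq)\,\Pi\Upsilon .
\end{equation}

\begin{proposition}[Symmetric form of the Euler equations]\label{P:Symmetric}
There are regular coefficients $\widetilde M^I$, $F_0$, $F_1$, depending only on $Y$ and smoothly on $K$, such that the $5\times5$ matrices $\widetilde M^I$ are symmetric and
\begin{equation}\label{E:Veq}
\B V+M^Ie_IV=\omega F_0+F_1\cdot(\hk,b),\qquad M^I\eqdef y\,\Upsilon^{-1}\widetilde M^I\Upsilon .
\end{equation}
The matrices $M^I$ and $M^I\Upsilon^{-1}$ are regular coefficients, and
\begin{equation}\label{E:dM}
|\Upsilon M^I\Upsilon^{-1}|\le C,\qquad|\Upsilon(\partial M^I)\Upsilon^{-1}|\le C|\partial V| .
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathbf f_I\in\mathbb R^5$ be the unit vector in the $v_I$ slot, and set
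\[
\mathbf c=\Big(\sqrt K,\frac{-K}{\sqrt{1-K}},0,0,0\Big),\qquad\mathbf n=\Big(0,\frac{-y}{\sqrt{1-K}},v\Big),\qquad C^I=\mathbf c\,\mathbf f_I^{\top}+\mathbf f_I\mathbf c^{\top}.
\]
Multiply \eqref{E:zeq} by $\sqrt K\,y$ and \eqref{E:qeq} by $y/\sqrt{1-K}$. Together with \eqref{E:veq}, the resulting equations read
\[
\Upsilon\B V+y\,C^I\Upsilon e_IV=\Upsilon\mathbf s-\lambda\mathbf n,\qquad\mathbf s\eqdef\Big(S_0,\frac{\mu\omega-KS_0}{1-K},S_1,S_2,S_3\Big).
\]
On $\mathbb S^3_+$ we have $|\mathbf n|\ge1$. Hence the orthogonal projection $\mathsf P=\I-|\mathbf n|^{-2}\mathbf n\mathbf n^\top$ is a regular coefficient. Identity \eqref{E:sphere} says that $\mathbf n\cdot\Upsilon\,dV=0$, so $\mathsf P$ fixes $\Upsilon\B V$ and $\Upsilon e_IV$. Applying $\Upsilon^{-1}\mathsf P$ therefore removes $\lambda$ and gives \eqref{E:Veq}, with $\widetilde M^I=\mathsf PC^I\mathsf P$ and with right-hand side $\Upsilon^{-1}\mathsf P\Upsilon\mathbf s$. Now
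\[
\Upsilon^{-1}\mathsf P\Upsilon=\I-|\mathbf n|^{-2}(\Upsilon^{-1}\mathbf n)(\Upsilon\mathbf n)^\top,\qquad\Upsilon^{-1}\mathbf n=\Big(0,\frac{-1}{1-K},v\Big),\qquad\Upsilon\mathbf n=(0,-y^2,v).
\]
This matrix is regular, and $\mathbf s$ is linear in $(\omega,\hk,b)$ with coefficients polynomial in $v$. This defines $F_0$ and $F_1$.

Since $y\Upsilon^{-1}$ is a polynomial in $y$, both $M^I$ and $M^I\Upsilon^{-1}$ are regular. Finally, $\Upsilon M^I\Upsilon^{-1}=y\widetilde M^I$, and \eqref{E:dUpsilon} gives
\[
\Upsilon(\partial M^I)\Upsilon^{-1}=y\big\{\partial\widetilde M^I+(\partial q)\big(\Pi\widetilde M^I-\widetilde M^I\Pi-\widetilde M^I\big)\big\}.
\]
This proves \eqref{E:dM}.
\end{proof}

\subsection{The continuation principle}

\begin{proposition}\label{P:Continuation}
Consider a Gaussian solution on $[0,T)$ with $T<\infty$. If $|E-\I|\le1/2$ and if $\U$ and $\partial\U$ are bounded, then it extends to a Gaussian solution on a longer interval.
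\end{proposition}

\begin{proof}
Since $q$ is bounded, $\Upsilon$ is uniformly invertible. Thus \eqref{E:Eeq}--\eqref{E:beq} and \eqref{E:Veq} form a quasilinear symmetrizable hyperbolic system for $\U$, with symmetrizer $\Upsilon^2$ on the fluid block. Its coefficients are smooth near the closure of the range of $\U$. A smooth solution of such a system that is bounded in $C^1$ on a finite time interval is bounded in every $H^M$ \cite[Chapter 16, Sections 1--2]{Ta}. Hence the solution extends smoothly to $t=T$, where it induces an initial data set.

Apply Theorem \ref{T:MGHD} to these data, introduce Gaussian coordinates, and continue the frame by parallel transport. The two solutions satisfy the same evolution system and agree at $t=T$. All their time derivatives therefore agree there, and they join smoothly.
\end{proof}

\subsection{A family of initial data}
The following data are used in Sections \ref{SS:Breakdown} and \ref{SS:Rendall}. Let
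\[
X\eqdef(\sin x^2,\sin x^3,\sin x^1).
\]
Then $\dv X=0$, $\Delta X=-X$, and $X(0)=0$. The matrix $\partial X(0)$ is invertible and not symmetric.

\begin{lemma}\label{L:Data}
For small $s$ there are initial data sets $\Dat_s$, invariant under $x\mapsto-x$ and depending smoothly on $s$, such that $\Dat_0=\widetilde\Dat$ and, at $t=0$,
\[
E=\I,\qquad\tr\hk=0,\qquad z=O(s^2),\qquad v=sX+O(s^2)
\]
in every $H^M$.
\end{lemma}

\begin{proof}
Take $\mathring g=\mathring a^2\sum(dx^i)^2$ and $\hk_{IJ}=s(1+K)\mathring a\,\trho(0)(\partial_IX_J+\partial_JX_I)$. The constraints become the pointwise equations
\[
m(1+K|v|^2)=\trho(0)-\tfrac12|\hk|^2,\qquad mv=s\,\trho(0)X .
\]
The inverse function theorem solves them uniquely for $(m,v)$ near $(\trho(0),0)$. The solution has $m$ even in $x$, $v$ odd in $x$, $m=\trho(0)+O(s^2)$, and $v=sX+O(s^2)$.
\end{proof}

\section{Norms and the Bootstrap Assumption}\label{S:Norms}

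From now on $1/3<K<2/3$, so that $0<\mu<\nu<\sigma<1$.

\subsection{The definitions of $A$ and $N$}
By \eqref{E:regular} and Proposition \ref{P:Symmetric}, there is an absolute constant $A_0$ such that
\begin{equation}\label{E:A0}
|dF_0[\dot V]|\le A_0|\Upsilon\dot V|,\qquad|F_1\cdot\zeta|\le A_0|\zeta|
\end{equation}
for all vectors $\dot V$ and $\zeta$, all $Y\in\mathbb S^3_+$, and all $K\in[1/3,2/3]$. We first fix $A$ and then an integer $N$ by
\begin{equation}\label{E:AN}
A\eqdef2A_0+9,\qquad N\ge\frac{A+5}{\delta}.
\end{equation}

\subsection{The norms}
For $1\le|\va|\le N$, let
\[
\U_{\va}\eqdef
\begin{cases}
\partial_{\va}\U&\text{if }|\va|<N,\\
\big(\Upsilon\partial_{\va}V,\partial_{\va}E,\partial_{\va}\hk,\partial_{\va}b\big)&\text{if }|\va|=N .
\end{cases}
\]

\begin{definition}
The low order norm, the high order energy, and the total norm are
\begin{align*}
\Lo(t)&\eqdef\|E-\I\|_{C^1}+e^t\|\hk\|_{L^\infty}+\|z\|_{L^\infty}+e^{-\mu t}\big(\|W\|_{L^\infty}+\|\partial V\|_{L^\infty}\big),\\
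\Hi^2(t)&\eqdef\sum_{1\le|\va|\le N}e^{-2(A+|\va|\nu)t}\|\U_{\va}\|_{L^2}^2,\\
\To(t)&\eqdef\Lo(t)+\Hi(t).
\end{align*}
\end{definition}

If $\eps=d_N(\Dat,\widetilde\Dat)$ is small, then $\To(0)\le C\eps$. Since $\Upsilon$ appears only at top order, we have
\begin{equation}\label{E:subtop}
\|\partial^j\U\|_{L^2}\le Ce^{(A+j\nu)t}\Hi,\qquad1\le j\le N-1 .
\end{equation}

In Sections \ref{S:Sobolev} and \ref{SS:Inequalities} we consider a Gaussian solution on $[0,T)$ that satisfies the \emph{bootstrap assumption}
\begin{equation}\label{E:bootstrap}
\To(t)\le1/2,\qquad0\le t<T .
\end{equation}

\section{Sobolev Estimates}\label{S:Sobolev}

\subsection{Pointwise estimates}
Our choice of $N$ ensures that one more derivative costs at most $e^{\sigma t}$.

\begin{lemma}\label{L:Interpolation}
Let $t\ge0$, $\beta\ge-1$, and $L\ge0$. Suppose that a smooth function $\psi$ on $\T^3$ satisfies $\|\psi\|_{L^\infty}\le e^{\beta t}L$ and $\|\partial\psi\|_{H^{N-3}}\le e^{(A+N\nu)t}L$. Then $\|\partial\psi\|_{L^\infty}\le Ce^{(\beta+\sigma)t}L$.
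\end{lemma}

\begin{proof}
Lemma \ref{L:Landau} with $M=N-4$ gives the bound with $\sigma$ replaced by $(A+N\nu-\beta)/(N-4)$. This number is at most $\sigma$, because \eqref{E:AN} gives $(N-4)\sigma=N\nu+N\delta-4\sigma\ge N\nu+A+1$.
\end{proof}

\begin{proposition}\label{P:Pointwise}
Under \eqref{E:bootstrap}, the following estimates hold pointwise:
\begin{subequations}
\begin{gather}
|\hk|+|b|\le Ce^{-t}\To,\qquad|\partial\hk|+|\partial b|\le Ce^{-\delta t}\To,\qquad|\partial^2E|\le Ce^{\sigma t}\To,\label{E:metricpointwise}\\
|\partial\U|\le Ce^{\mu t}\To,\qquad|\partial^2\U|\le Ce^{(\mu+\sigma)t}\To,\label{E:Upointwise}\\
\gamma^{1-K}\le Ce^{\mu t},\qquad m\le m\gamma\le Ce^{-t},\qquad|\text{\rm matter terms}|\le Ce^{-4t}\To,\label{E:matterpointwise}\\
|\B z|+|\R|+|\partial\B^i|\le Ce^{-3\delta t}\To,\qquad|\partial(\B z)|+|\partial\R|\le Ce^{(\mu-\delta)t}\To .\label{E:errorpointwise}
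\end{gather}
\end{subequations}
\end{proposition}

\begin{proof}
\emph{Proof of \eqref{E:metricpointwise}--\eqref{E:Upointwise}}: The first bound follows from the definition of $\Lo$ and from $|b|\le Ce^{-t}|\partial E|$. By \eqref{E:subtop}, the second hypothesis of Lemma \ref{L:Interpolation} holds with $L=C\To$ for the components of $\U$ and of $\partial\U$. Applying the lemma to $\hk$ and $b$ with $\beta=-1$ gives the second bound, and hence the bound for $\partial\U$. Applying it to $\partial E$ with $\beta=0$, and to $\partial\U$ with $\beta=\mu$, gives the remaining two.

\emph{Proof of \eqref{E:matterpointwise}}: Since $\gamma^{1-K}=\gamma^{1-K}|v|^2+\gamma^{-1-K}$, we have
\begin{equation}\label{E:gammaW}
\max\{1,|W|\}\le\gamma^{1-K}\le1+|W|\le Ce^{\mu t}.
\end{equation}
Thus $m=\trho\,e^{(1+K)z}\gamma^{1-K}\le Ce^{-4t}$. As $K<2/3$, we have $\mu/(1-K)<3$. Hence $\gamma\le Ce^{3t}$ and $m\gamma\le Ce^{-t}$. A matter term is bounded by $C(|m-\trho|+m|v|)$. By \eqref{E:gammaW}, this is at most $C\trho\,(|z|+|W|)\le Ce^{-4t}\To$.

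\emph{Proof of \eqref{E:errorpointwise}}: Both $\B z$ and $\R$ are linear combinations of $a^{-1}\partial V$, $\hk$, and $b$ with regular coefficients. Also $\B^i=a^{-1}v_IE_I^i$. This gives the first estimate, since $1-\mu=3\delta$. The left-hand side of the second is bounded by
\[
C\big\{e^{-t}|\partial^2V|+e^{-t}|\partial\U|^2+|\partial\hk|+|\partial b|+|\partial\U|(|\hk|+|b|)\big\},
\]
and each of these terms is at most $Ce^{(\mu-\delta)t}\To$.
\end{proof}

\subsection{Estimates of products}
By a \emph{product of order $n$} we mean an expression $\partial_{\va_1}U_1\cdots\partial_{\va_r}U_r$, where $r\ge2$, the $U_i$ are components of $\U$, $1\le|\va_i|\le N-1$, and $\sum|\va_i|=n$.

\begin{lemma}\label{L:Products}
Under \eqref{E:bootstrap}, the $L^2$ norm of a product of order $n$ is at most $Ce^{(A+n\nu-\delta)t}\Hi$ if $n\le N$, and at most $Ce^{(A+n\nu)t}\Hi$ if $n=N+1$.
\end{lemma}

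\begin{proof}
Suppose first that $n-r+1\le N-1$. Apply Lemma \ref{L:Moser} to components of $\partial\U$. By \eqref{E:subtop} and \eqref{E:Upointwise}, the norm is at most
\[
C\|\partial\U\|_{L^\infty}^{r-1}\|\partial^{n-r+1}\U\|_{L^2}\le Ce^{(A+n\nu-(r-1)\delta)t}\Hi .
\]
The only other case is $n=N+1$ and $r=2$. Then both factors carry at least two derivatives, and we apply Lemma \ref{L:Moser} to components of $\partial^2\U$. Since $\mu+\sigma=2\nu$, this gives the bound $C\|\partial^2\U\|_{L^\infty}\|\partial^{N-1}\U\|_{L^2}\le Ce^{(A+(N+1)\nu)t}\Hi$.
\end{proof}

\subsection{The differentiated equations}
In the next proposition it is essential that $A$ does not depend on $N$.

\begin{proposition}\label{P:Commuted}
Assume \eqref{E:bootstrap}, and let $1\le j=|\va|\le N$. Then
\[
\partial_t\U_{\va}+\mathcal A^i\partial_i\U_{\va}=\mathcal B_{\va}+\mathcal N_{\va},
\]
where the matrices $\mathcal A^i$ are symmetric and
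\[
|\partial_i\mathcal A^i|\le Ce^{-\delta t},\qquad|\mathcal B_{\va}|\le A|\U_{\va}|,\qquad\|\mathcal N_{\va}\|_{L^2}\le Ce^{(A+j\nu-\delta)t}\Hi .
\]
\end{proposition}

\begin{proof}
We call a term \emph{negligible} if it obeys the bound claimed for $\mathcal N_{\va}$, and we write $\simeq$ for equality up to negligible terms. By Lemma \ref{L:Products}, the definition of $\Hi$, and $1-\nu=2\delta$, a term is negligible if it is pointwise bounded by a constant times one of the following:
\begin{enumerate}
\item[(a)] the absolute value of a product of order $j$;
\item[(b)] $e^{-t}$ times the absolute value of a product of order $j+1$;
\item[(c)] $e^{-\delta t}|\U_{\vb}|$ with $|\vb|=j$;
\item[(d)] $e^{-t}|\U_{\vb}|$ with $|\vb|=j+1\le N$.
\end{enumerate}
For a regular coefficient $G$, the chain rule shows that $\partial_{\va}G-dG[\partial_{\va}V,\partial_{\va}E]$ is a sum of products of order $j$ with bounded coefficients. We also note that $e^{-t}|\partial\U|\le Ce^{-\delta t}$.

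\emph{The gravitational equations}: Apply $\partial_{\va}$ to \eqref{E:Eeq}--\eqref{E:beq}. The commutator with $\curl$ consists of terms $a^{-1}\partial^{j_1}E\,\partial^{j_2}(\hk,b)$ with $j_1,j_2\ge1$ and $j_1+j_2=j+1$. These are of type (b), unless one factor has order $N$, in which case they are of type (c). By \eqref{E:metricpointwise}, $\partial_{\va}Q$ and $\partial_{\va}(\hk E)-(\partial_{\va}\hk)E$ consist of terms of types (a) and (c). Replacing $\omega$ by $1$ produces terms of type (c).

For a matter term, recall that $\ln m$ is linear in $V$ up to a function of $t$. Hence $\partial_{\va}(mP(Y))$ is bounded by $Cm|\partial_{\va}V|$ plus terms of type (a). By \eqref{E:matterpointwise},
\[
m|\partial_{\va}V|\le Cm\gamma\,|\Upsilon\partial_{\va}V|\le Ce^{-t}|\U_{\va}|,
\]
which is of type (c). We conclude that
\begin{equation}\label{E:commutedgravity}
\begin{aligned}
\partial_t\partial_{\va}E&\simeq-(\partial_{\va}\hk)E,\\
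\partial_t\partial_{\va}\hk+\curl\partial_{\va}b&\simeq-3\partial_{\va}\hk+(\tr\partial_{\va}\hk)\I,\\
\partial_t\partial_{\va}b-\curl\partial_{\va}\hk&\simeq-\partial_{\va}b .
\end{aligned}
\end{equation}
The three right-hand sides are bounded by $2|\U_{\va}|$, $3|\U_{\va}|$, and $|\U_{\va}|$.

\emph{The source of the fluid equation}: Let $\mathcal F_{\va}\eqdef dF_0[\partial_{\va}V]+F_1\cdot\partial_{\va}(\hk,b)$. By \eqref{E:A0}, $|\mathcal F_{\va}|\le2A_0|\U_{\va}|$ for every $j\le N$. The derivative $\partial_{\va}$ of the right-hand side of \eqref{E:Veq} differs from $\mathcal F_{\va}$ by terms of type (a) and by
\[
(\omega-1)\,dF_0[\partial_{\va}V]+dF_1[\partial_{\va}V]\cdot(\hk,b).
\]
By \eqref{E:regular}, this is of type (c), also when $j=N$.

\emph{The fluid equation for $j<N$}: The left-hand side of \eqref{E:Veq} is $\partial_tV+a^{-1}\mathcal M^i\partial_iV$, with the regular coefficients $\mathcal M^i\eqdef E_I^i(v_I\I+M^I)$. The commutator with $\partial_{\va}$ is of type (b). Since $M^I\Upsilon^{-1}$ is bounded, we have $|M^Ie_I\partial_{\va}V|\le Ce^{-t}|\Upsilon\partial\partial_{\va}V|$, which is of type (d). Hence
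\begin{equation}\label{E:commutedlow}
\B\partial_{\va}V\simeq\mathcal F_{\va}.
\end{equation}

\emph{The fluid equation for $j=N$}: We apply $\Upsilon\partial_{\va}$ to \eqref{E:Veq}. Multiplication by the bounded matrix $\Upsilon$ preserves negligible terms. The commutator terms are of type (b), except for those with a factor of order $N$. These are constant multiples of
\[
a^{-1}\Upsilon\,d\mathcal M^i[\partial_{\va}V,\partial_{\va}E]\,\partial_iV\qquad\text{and}\qquad a^{-1}\big\{\Upsilon(\partial\mathcal M^i)\Upsilon^{-1}\big\}\Upsilon\partial_{\vb}V,\quad|\vb|=N .
\]
The first is of type (c) by \eqref{E:regular}, and the second by \eqref{E:dM}. Write $\Psi=\Upsilon\partial_{\va}V$. By \eqref{E:dUpsilon},
\[
\Upsilon(\B+M^Ie_I)\partial_{\va}V=\B\Psi+y\widetilde M^Ie_I\Psi+(\B q)\Pi\Psi+y(e_Iq)\widetilde M^I\Pi\Psi .
\]
The last term is of type (c). We evaluate $\B q$ by \eqref{E:Weq} and \eqref{E:errorpointwise}, and obtain
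\begin{equation}\label{E:commutedtop}
\B\Psi+y\widetilde M^Ie_I\Psi\simeq\Upsilon\mathcal F_{\va}-\frac{\mu|v|^2}{1-K|v|^2}\,\Pi\Psi .
\end{equation}
Since $\mu/(1-K)<3$, the right-hand side is bounded by $(2A_0+3)|\U_{\va}|$.

\emph{Conclusion}: We let $\mathcal B_{\va}$ consist of the right-hand sides of \eqref{E:commutedgravity} and of either \eqref{E:commutedlow} or \eqref{E:commutedtop}. Then $|\mathcal B_{\va}|\le(2A_0+9)|\U_{\va}|$. In both cases the $\mathcal A^i$ are symmetric and equal to $a^{-1}$ times regular coefficients. Hence $|\partial_i\mathcal A^i|\le Ce^{-t}|\partial\U|\le Ce^{-\delta t}$.
\end{proof}

\section{Global Existence}\label{S:Global}

\subsection{Integral inequalities for the norms}\label{SS:Inequalities}

\begin{proposition}\label{P:Inequalities}
Under \eqref{E:bootstrap}, for $0\le t<T$ we have
\begin{subequations}
\begin{align}
\Hi(t)&\le C\Hi(0),\label{E:highinequality}\\
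\Lo(t)&\le C\Lo(0)+C\int_0^te^{-\delta\tau}\To(\tau)\,d\tau .\label{E:lowinequality}
\end{align}
\end{subequations}
\end{proposition}

\begin{proof}
\emph{Proof of \eqref{E:highinequality}}: Proposition \ref{P:Commuted} and integration by parts give
\[
\frac12\frac d{dt}\|\U_{\va}\|_{L^2}^2\le(A+Ce^{-\delta t})\|\U_{\va}\|_{L^2}^2+Ce^{(A+|\va|\nu-\delta)t}\Hi\,\|\U_{\va}\|_{L^2}.
\]
We multiply by $e^{-2(A+|\va|\nu)t}$ and sum over $\va$. The derivative of this weight absorbs the term with coefficient $A$. We are left with $\frac d{dt}\Hi^2\le Ce^{-\delta t}\Hi^2$, and Gronwall's inequality applies.

\emph{Proof of \eqref{E:lowinequality}}: We treat the terms of $\Lo$ in turn, using Proposition \ref{P:Pointwise}.

By \eqref{E:Eeq}, $\|\partial_tE\|_{C^1}\le Ce^{-\delta t}\To$. This controls $E-\I$.

By \eqref{E:spatialEinstein}, $|\overline{\Ric}|\le C(e^{-t}|\partial b|+|b|^2+|\hk|^2)\le Ce^{-(1+\delta)t}\To$. Thus \eqref{E:ADM} gives
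\[
\partial_t(e^t\hk)+(3\omega-1)e^t\hk+\omega\tr(e^t\hk)\I=O(e^{-\delta t}\To).
\]
The two undifferentiated terms on the left have nonnegative scalar product with $\hk$. This controls $e^t\hk$.

For the fluid we integrate along the integral curves of $\B$. These are parametrized by $t$ and foliate $[0,T)\times\T^3$. By \eqref{E:Weq}, \eqref{E:matterpointwise}, and \eqref{E:errorpointwise},
\[
|\B z|+|\B(a^{-\mu}W)|\le Ce^{-3\delta t}\To,
\]
which controls $z$ and $W$. Next,
\begin{equation}\label{E:dzeq}
\B\partial_iz=\partial_i(\B z)-(\partial_i\B^j)\partial_jz=O(e^{(\mu-\delta)t}\To).
\end{equation}
Since $e^{-\mu t}\int_0^te^{(\mu-\delta)\tau}\To\,d\tau\le\int_0^te^{-\delta\tau}\To\,d\tau$, this controls $\partial z$.

It remains to estimate $\partial q$ and $\partial v$. Let
\[
Z_i\eqdef\gamma^{K-1}\partial_iW=\partial_iv+(1-K)v\,\partial_iq .
\]
By \eqref{E:sphere}, for each $i$,
\begin{equation}\label{E:Zcoercive}
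|Z_i|^2=|\partial_iv|^2+(1-K)\big(2y^2+(1-K)|v|^2\big)(\partial_iq)^2 .
\end{equation}
Hence $|Z|$ is comparable to $|\partial v|+|\partial q|$, uniformly on $\mathbb S^3_+$. Differentiating \eqref{E:Weq}, we find
\[
\B Z_i=\big(\mu\omega-(1-K)\B q\big)Z_i+\partial_i\R+(1-K)(\partial_iq)\R-(\partial_i\B^j)Z_j .
\]
We insert the formula for $\B q$ from \eqref{E:Weq} and use \eqref{E:errorpointwise} to obtain
\[
\B(a^{-\mu}Z_i)+\frac{(1-K)\mu\omega|v|^2}{1-K|v|^2}\,a^{-\mu}Z_i=O(e^{-\delta t}\To).
\]
The coefficient on the left is nonnegative. Integration along $\B$ therefore controls $a^{-\mu}Z$, which completes the proof.
\end{proof}

\subsection{The global existence theorem}

\begin{theorem}[Global existence]\label{T:Global}
Let $1/3<K<2/3$, let $N$ satisfy \eqref{E:AN}, and fix an FLRW background. There are constants $\eps_0,C_*>0$ with the following property. Every initial data set $\Dat$ with $\eps\eqdef d_N(\Dat,\widetilde\Dat)\le\eps_0$ launches a Gaussian solution on $[0,\infty)$, and
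\begin{equation}\label{E:globalbound}
\To(t)\le C_*\eps\qquad\text{for all }t\ge0 .
\end{equation}
In particular,
\begin{equation}\label{E:geometricbounds}
\|a^{-2}\bar g_{ij}-\delta_{ij}\|_{C^1}\le C\eps,\qquad|\hk|\le C\eps e^{-t},\qquad|e_Iv_J|+|e_I\ln\rho|\le C\eps e^{-(2-3K)t}.
\end{equation}
\end{theorem}

\begin{proof}
Let $T_*$ be the supremum of the times $T$ such that a Gaussian solution exists on $[0,T)$ and satisfies \eqref{E:bootstrap}. Since $\To(0)\le C\eps$, we have $T_*>0$ for small $\eps_0$. Proposition \ref{P:Inequalities} gives
\[
\To(t)\le C\eps+C\int_0^te^{-\delta\tau}\To(\tau)\,d\tau,\qquad0\le t<T_*,
\]
with $C$ independent of $T_*$. By Gronwall's inequality, $\To\le C_*\eps$ on $[0,T_*)$ with $C_*$ independent of $T_*$. We choose $\eps_0$ so that $C_*\eps_0\le1/4$.

Suppose that $T_*<\infty$. By Proposition \ref{P:Pointwise}, $\U$ and $\partial\U$ are bounded on $[0,T_*)\times\T^3$. By Proposition \ref{P:Continuation}, the solution extends past $T_*$. Since $\To$ is continuous, \eqref{E:bootstrap} continues to hold for a short time, a contradiction. Hence $T_*=\infty$. The bounds \eqref{E:geometricbounds} follow from the definition of $\Lo$, because $a^2\bar g^{ij}=E_I^iE_I^j$ and $1-\mu=2-3K$.
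\end{proof}

\subsection{Future geodesic completeness}

\begin{theorem}[Future geodesic completeness]\label{T:Complete}
The spacetime of Theorem \ref{T:Global} is future causally geodesically complete. It is the entire causal future of the initial slice in the maximal globally hyperbolic development.
\end{theorem}

\begin{proof}
Since $\omega\ge1$ and $|\hk|\le1/2$, the form $k$ is positive definite. Consider a future-directed causal geodesic $(t,x)$ with affine parameter $\tau$. Then $|x'|_{\bar g}\le t'$, $t'>0$, and $t''=-k(x',x')\le0$. Hence $t'$ is bounded. On bounded intervals of $\tau$, the geodesic and its velocity therefore remain in a compact set, and so the geodesic is complete.

After we attach a short past neighborhood of $\{t=0\}$, our spacetime is a globally hyperbolic development. Thus it embeds in the maximal one. In the latter, every point to the future of the compact spacelike Cauchy hypersurface $\{t=0\}$ lies on a timelike geodesic normal to it \cite[Chapter 14]{ON}. These geodesics are the complete curves $x=\text{const}$, so the embedding covers the future.
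\end{proof}

\subsection{On the failure of the decay estimates for $K\ge2/3$}\label{SS:Breakdown}
It is classical in cosmological perturbation theory that the vorticity scales like $a^{3K-2}$; see e.g.\ \cite{BH}. The next proposition is a nonlinear version of this fact.

Let $1/3<K<1$, and consider the maximal development of $\Dat_s$ with $s\ne0$ small. By Theorem \ref{T:MGHD}, the map $x\mapsto-x$ extends to an isometry that preserves $u$. It fixes the normal geodesic $\ell$ issuing from $x=0$ and acts as $-1$ on the vectors orthogonal to $\ell$. Hence $u$ is tangent to $\ell$. We parametrize $\ell$ by proper time $t$, parallel transport the $e_I$ along it, and set $\Xi_{IJ}\eqdef g(D_{e_I}u,e_J)$. On the background, $\Xi=\omega\I$.

\begin{proposition}\label{P:Breakdown}
If $1/3<K<2/3$, then $|\Xi-\omega\I|$ is bounded above and below by positive multiples of $e^{-(2-3K)t}$. If $2/3\le K<1$, then either $\ell$ is future incomplete or $\int_0^\infty|\Xi-\omega\I|\,dt=\infty$.
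\end{proposition}

Thus the last rate in \eqref{E:geometricbounds} is optimal, and for $K\ge2/3$ the bounds \eqref{E:geometricbounds} cannot hold with any positive decay exponents.

\begin{proof}
Let $h\eqdef(\rho/\bar\rho)^{K/(1+K)}$ and $w\eqdef hu^\flat$. By \eqref{E:Euler},
\begin{equation}\label{E:weq}
u(h)=-Kh\dv u,\qquad D_uw=-dh,\qquad\iota_udw=0 .
\end{equation}
By Cartan's formula, the Lie derivative of $dw$ along $u$ vanishes. Along $\ell$ we have $dw(e_I,e_J)=h\varpi_{IJ}$, where $\varpi\eqdef\Xi-\Xi^\top$. Therefore
\[
\frac{d}{dt}\varpi=K(\tr\Xi)\varpi-\Xi\varpi-\varpi\Xi^\top .
\]
By Lemma \ref{L:Data}, $\varpi(0)\neq0$. Hence $\varpi$ never vanishes, and
\[
\Big|\frac d{dt}\ln|\varpi|-(3K-2)\Big|\le C|\Xi-\omega\I|+C(\omega-1).
\]
If $\ell$ is complete and $|\Xi-\omega\I|$ is integrable, it follows that
\[
2|\Xi-\omega\I|\ge|\varpi|\ge c\,e^{(3K-2)t}
\]
for some $c>0$. For $K\ge2/3$ this contradicts integrability. For $K<2/3$, we have $\Xi_{IJ}-\omega\delta_{IJ}=\hk_{IJ}+e_Iv_J$ along $\ell$. Then \eqref{E:geometricbounds} gives the upper bound and hence integrability, and the lower bound follows.
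\end{proof}

\section{Asymptotics}\label{S:Asymptotics}

In this section we consider the solutions of Theorem \ref{T:Global}, decreasing $\eps_0$ if necessary. The estimates of Section \ref{S:Sobolev} hold for all $t\ge0$, with $\To\le C_*\eps$.

\subsection{The limits of the metric and the fluid}
Let $\xi$ be the restriction of the one-form $w=hu^\flat$ from \eqref{E:weq} to the slices of constant $t$. Since $h=a^{-3K}e^{K(z-q)}$, we have
\begin{equation}\label{E:xiW}
E_I^i\xi_i=a^{-\mu}e^{Kz}W_I .
\end{equation}
Let $\Theta:[0,\infty)\to[1,\infty)$ be the inverse of the increasing function $\gamma\mapsto\gamma^{-K}\sqrt{\gamma^2-1}$. Then $\gamma=\Theta(|W|)$ and $\Theta(0)=1$. As $r\to\infty$, we have $r^{-1/(1-K)}\Theta(r)\to1$.

\begin{theorem}[Asymptotics]\label{T:Asymptotics}
There are a $C^1$ Riemannian metric $g_\infty$, a $C^1$ one-form $\xi_\infty$, and a continuous function $z_\infty$ on $\T^3$ such that
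\begin{subequations}
\begin{align}
\|a^{-2}\bar g-g_\infty\|_{C^0}+\|\xi-\xi_\infty\|_{C^0}&\le C\eps e^{-t},\label{E:C0limit}\\
\|a^{-2}\bar g-g_\infty\|_{C^1}+\|\xi-\xi_\infty\|_{C^1}&\le C\eps e^{-\delta t},\label{E:C1limit}\\
\|z-z_\infty\|_{C^0}&\le C\eps e^{-3\delta t}.\label{E:zlimit}
\end{align}
\end{subequations}
With $r_\infty\eqdef e^{-Kz_\infty}|\xi_\infty|_{g_\infty}$, we have, uniformly on $\T^3$,
\begin{equation}\label{E:uniform}
\gamma=\Theta(a^\mu r_\infty)\big(1+O(\eps e^{-3\delta t})\big),\qquad\frac{\rho}{\trho}=\Big(\frac{e^{z_\infty}}{\Theta(a^\mu r_\infty)}\Big)^{1+K}\big(1+O(\eps e^{-3\delta t})\big).
\end{equation}
In particular, the following holds at each fixed $x$ as $t\to\infty$. If $\xi_\infty(x)=0$, then $v\to0$ and $a^{3(1+K)}\rho$ has a positive limit. If $\xi_\infty(x)\ne0$, then $|v|\to1$, and $a^{-\mu/(1-K)}\gamma$ and $a^{2(1+K)/(1-K)}\rho$ have positive limits.
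\end{theorem}

\begin{proof}
\emph{The limits of $\bar g$ and $z$}: By \eqref{E:Eeq} and \eqref{E:metricpointwise}, $|\partial_tE|\le C\eps e^{-t}$ and $|\partial_t\partial E|\le C\eps e^{-\delta t}$. This gives the claims for $\bar g$. Since $|\B^i|\le Ce^{-t}$, the estimates \eqref{E:Upointwise} and \eqref{E:errorpointwise} give $|\partial_tz|\le C\eps e^{-3\delta t}$, which proves \eqref{E:zlimit}.

\emph{The limit of $\xi$}: The spatial coordinate components of $D_uw=-dh$ are
\[
\B\xi_i=\tfrac12h\gamma\,\B^j\B^l\partial_i\bar g_{jl}-Khy\,\partial_i(z-q).
\]
Here $\B^j\B^l\partial_i\bar g_{jl}$ is linear in $\partial E$ with regular coefficients. Since $3K=1+\mu$, \eqref{E:matterpointwise} gives
\[
h\gamma=a^{-3K}e^{Kz}\gamma^{1-K}\le Ce^{-t},\qquad hy\le Ce^{-(1+\mu)t}.
\]
The gradients of $\ln(h\gamma)$ and $\ln(hy)$ are bounded by $C|\partial V|$. Proposition \ref{P:Pointwise} therefore yields
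\[
|\B\xi|\le C\eps e^{-t},\qquad|\partial(\B\xi)|\le C\eps e^{(\sigma-1)t}=C\eps e^{-\delta t}.
\]
We apply Gronwall's inequality along $\B$ to the identity $\B\partial_j\xi=\partial_j(\B\xi)-(\partial_j\B^l)\partial_l\xi$. It shows that $|\partial\xi|\le C\eps$, and then that $|\B\partial\xi|\le C\eps e^{-\delta t}$.

By \eqref{E:xiW}, $\xi$ is the product of the bounded function $a^{-\mu}e^{Kz+(1-K)q}$ and a regular coefficient. The chain rule, \eqref{E:subtop}, and Lemma \ref{L:Products} give $\|\partial^j\xi\|_{L^2}\le C\eps e^{(A+j\nu)t}$ for $1\le j\le N-1$. Lemma \ref{L:Interpolation}, applied to $\partial\xi$ with $\beta=0$, now gives $|\partial^2\xi|\le C\eps e^{\sigma t}$. Writing $\partial_t=\B-\B^i\partial_i$, we conclude that $|\partial_t\xi|\le C\eps e^{-t}$ and $|\partial_t\partial\xi|\le C\eps e^{-\delta t}$. This proves \eqref{E:C0limit} and \eqref{E:C1limit}.

\emph{Proof of \eqref{E:uniform}}: By \eqref{E:xiW}, $|W|=a^\mu e^{-Kz}|\xi|_{a^{-2}\bar g}$. Since $a^\mu e^{-t}\le Ce^{-3\delta t}$, the estimates \eqref{E:C0limit} and \eqref{E:zlimit} give
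\[
\big||W|-a^\mu r_\infty\big|\le C\eps e^{-3\delta t}(1+a^\mu r_\infty).
\]
At $r=|W|$ we compute, using \eqref{E:gammaW}, that
\[
0\le(\ln\Theta)'(r)=\frac{|v|\,\gamma^{K-1}}{1-K|v|^2}\le\frac{C}{1+r},
\]
and this bound holds for all $r\ge0$. For small $\eps$, the mean value theorem gives $|q-\ln\Theta(a^\mu r_\infty)|\le C\eps e^{-3\delta t}$. Together with \eqref{E:zlimit} and the definition of $z$, this proves \eqref{E:uniform}. The last assertions follow from the behavior of $\Theta$ at $0$ and at $\infty$, and from $3+\mu/(1-K)=2/(1-K)$.
\end{proof}

\subsection{The fractional density gradient}\label{SS:Rendall}
By \eqref{E:globalbound}, the quantity $\mathcal G(t)\eqdef\|\partial\rho/\rho\|_{L^\infty}$ always satisfies $\mathcal G\le C\eps a^\mu$. In parts (i)--(iii) of the next theorem and in their proofs, the constants may depend on the solution.

\begin{theorem}[Blow-up of the fractional density gradient]\label{T:Rendall}
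\leavevmode
\begin{enumerate}
\item[(i)] If $\xi_\infty$ has no zero, then $\mathcal G$ is bounded.
\item[(ii)] If $\xi_\infty$ has a zero and $\xi_\infty\not\equiv0$, then $\mathcal G(t)\ge ct$ for large $t$, where $c>0$.
\item[(iii)] If $\xi_\infty(x_0)=0$, then for every $\zeta\in\mathbb R^3$,
\begin{equation}\label{E:profile}
\lim_{t\to\infty}\frac{\rho(t,x_0+a^{-\mu}\zeta)}{\rho(t,x_0)}=\Theta\Big(e^{-Kz_\infty(x_0)}\big|\zeta^j\partial_j\xi_\infty(x_0)\big|_{g_\infty}\Big)^{-(1+K)}.
\end{equation}
If moreover $\partial\xi_\infty(x_0)\neq0$, then $\mathcal G(t)\ge ca^{3K-1}$ for large $t$, where $c>0$.
\item[(iv)] There are $\eta,s_0>0$ such that, whenever $0<s<s_0$ and $d_N(\Dat,\Dat_s)<\eta s$, the one-form $\xi_\infty$ of the solution launched by $\Dat$ has a zero at which $\partial\xi_\infty$ is invertible. Thus $\mathcal G$ is comparable to $a^{3K-1}$ at late times for an open set of initial data whose closure contains $\widetilde\Dat$.
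\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Proof of (i)}: For large $t$, $|\xi|$ is bounded below. By \eqref{E:xiW} and \eqref{E:C1limit}, the direction $v/|v|$ then has bounded gradient. Also $\gamma\ge\gamma^{1-K}\ge|W|\ge ce^{\mu t}$. Hence $|v|\,\partial|v|=y^2\partial q$ is bounded, and so is $\partial v$.

Lemma \ref{L:Interpolation}, applied to $\partial v$ with $\beta=0$, gives $|\partial^2v|\le Ce^{\sigma t}$. By \eqref{E:zeq} and \eqref{E:metricpointwise}, $|\partial(\B z)|\le Ce^{-\delta t}$. Gronwall's inequality applied to the identity in \eqref{E:dzeq} shows that $\partial z$ is bounded. Now \eqref{E:xiW} gives $|\partial W|\le Ce^{\mu t}$, so $Z=\gamma^{K-1}\partial W$ is bounded. By \eqref{E:Zcoercive}, $\partial q$ is bounded, and hence so is $\partial\ln\rho=(1+K)\partial(z-q)$.

\emph{Proof of (ii)}: If $\xi_\infty(x_0)=0$ and $\xi_\infty(x_1)\neq0$, then \eqref{E:uniform} gives
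\[
\ln\rho(t,x_0)-\ln\rho(t,x_1)=\frac{(1+K)\mu}{1-K}\,t+O(1).
\]
The claim follows from the mean value theorem.

\emph{Proof of (iii)}: Since $\xi_\infty$ is $C^1$, we have $a^\mu\xi_\infty(x_0+a^{-\mu}\zeta)\to\zeta^j\partial_j\xi_\infty(x_0)$. As \eqref{E:uniform} is uniform in $x$, this gives \eqref{E:profile}. If $\partial\xi_\infty(x_0)\ne0$, the limit is less than $1$ for some $\zeta$. Then $\ln\rho$ changes by a fixed amount over the distance $a^{-\mu}|\zeta|$, and the lower bound follows.

\emph{Proof of (iv)}: Let $\eta\le1$ and let $s$ be small. Then $\eps\le Cs$, and Theorem \ref{T:Global} applies. Fix $t_1>0$, and let $C_1$ denote constants that may depend on $t_1$. On $[0,t_1]$, the bound \eqref{E:globalbound} shows that $V$, $E-\I$, $\hk$, and $b$ have $H^5$ norm at most $C_1s$. It follows that $q=-\frac12\ln(1-|v|^2)$ and $W-v$ have $H^5$ norm at most $C_1s^2$.

Let $\vartheta=\tr\hk$. We take the trace of \eqref{E:ADM} and eliminate $\bar R$ by \eqref{E:Ham}. Together with \eqref{E:zeq} and \eqref{E:Weq}, this gives
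\begin{equation}\label{E:linear}
\begin{aligned}
\partial_t\vartheta+2\omega\vartheta+\tfrac12(1+3K)(1+K)\trho\,z&=\mathrm{Err},\\
\partial_tz+a^{-1}\partial_IW_I+\vartheta&=\mathrm{Err},\\
\partial_tW_I-\mu\omega W_I+Ka^{-1}\partial_Iz&=\mathrm{Err}.
\end{aligned}
\end{equation}
The errors are at least quadratic, so their $H^3$ norms are at most $C_1s^2$. The left-hand side is a closed linear symmetrizable hyperbolic system, with energy density $\vartheta^2+Kz^2+|W|^2$.

Since $\dv X=0$, the homogeneous system has the solution $(\vartheta,z,W)=(0,0,s(a/\mathring a)^\mu X)$. By Lemma \ref{L:Data}, its data differ from ours by at most $Cs(\eta+s)$ in $H^3$. The $H^3$ energy estimate for \eqref{E:linear}, Sobolev embedding, and \eqref{E:xiW} give
\[
\|\xi(t_1)-s\,\mathring a^{-\mu}X\|_{C^1}\le C_1s(\eta+s).
\]
Combining this with \eqref{E:C1limit}, we obtain
\[
\big\|s^{-1}\mathring a^{\mu}\xi_\infty-X\big\|_{C^1}\le Ce^{-\delta t_1}+C_1(\eta+s),
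\]
where $C$ is independent of $t_1$. We make the right-hand side as small as we wish by first choosing $t_1$ large and then $\eta$ and $s_0$ small. Since $X$ has a nondegenerate zero at the origin, the inverse function theorem shows that $\xi_\infty$ has a nondegenerate zero nearby. Finally, the union of the balls $\{d_N(\Dat,\Dat_s)<\eta s\}$ over $0<s<s_0$ is open, and $\Dat_s\to\widetilde\Dat$ as $s\to0$.
\end{proof}

\begin{remark}
Suppose that the fluid is irrotational, as in \cite{RS}, with a globally defined potential. This means that $\xi(0)$ is exact. By \eqref{E:weq}, the Lie derivative of $w$ along $\B$ equals $-d(hy)$. Hence every $\xi(t)$ is exact, and so is $\xi_\infty$. It vanishes where its potential attains a maximum. For such data, therefore, either $\xi_\infty\equiv0$ or the fractional density gradient blows up.
\end{remark}

\appendix
\section{Sobolev-Moser Inequalities}

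We use two standard inequalities for smooth functions on $\T^3$. The first is the Landau-Kolmogorov inequality $\|\psi'\|_{L^\infty}\le C\|\psi\|_{L^\infty}^{1-1/M}\|\psi^{(M)}\|_{L^\infty}^{1/M}$, applied on coordinate lines and combined with the embedding $H^2\subset L^\infty$. The second follows from the Gagliardo-Nirenberg and H\"older inequalities; see \cite[Chapter 13, Section 3]{Ta} or the appendix of \cite{RS}.

\begin{lemma}\label{L:Landau}
For every integer $M\ge1$,
\[
\|\partial\psi\|_{L^\infty}\le C(M)\,\|\psi\|_{L^\infty}^{1-1/M}\,\|\partial\psi\|_{H^{M+1}}^{1/M}.
\]
\end{lemma}

\begin{lemma}\label{L:Moser}
If $|\va_1|+\dots+|\va_r|=M\ge0$, then
\[
\|\partial_{\va_1}\psi_1\cdots\partial_{\va_r}\psi_r\|_{L^2}\le C(r,M)\sum_{i=1}^r\|\partial^M\psi_i\|_{L^2}\prod_{l\ne i}\|\psi_l\|_{L^\infty}.
\]
\end{lemma}

\end{document}
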